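\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Controllability of Navier--Stokes by the normal velocity]{Small-time exact controllability of the Navier--Stokes equations by the normal velocity alone, despite infinitely many lost directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

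\begin{document}

\begin{abstract}
We consider the incompressible Navier--Stokes equations in dimension two or three, controlled by blowing and suction. The control is the normal velocity on a part of the boundary, and the tangential velocity vanishes on the whole boundary. In a disc, a ball or a periodic channel, the linearized system misses infinitely many directions.

For the two-dimensional channel, Chowdhury and Ervedoza obtained decay to rest at any exponential rate, and null controllability remained open. We prove that it holds locally, in arbitrarily small time. In every smooth bounded domain, we prove small-time local exact controllability to trajectories, with smooth normal controls supported in any prescribed open part of the boundary. If this part is the whole boundary, the result holds for initial data of any size.

The proof extends Bournissou's oscillating control variations to infinite codimension. Short travelling waves of normal velocity act, through the quadratic term, as a prescribed tangential velocity. The error is superlinear in the size of the state, and this compensates for the cost of controlling on a sequence of shrinking time intervals.
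\end{abstract}

\maketitle

\section{Introduction}

\subsection{The control system}
Let $d\in\{2,3\}$ and $T>0$. Let $\Omega$ be a $d$-dimensional domain with inward unit normal $\nu$, and let $\Gamma$ be a nonempty open subset of $\partial\Omega$. We study
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\partial_t u-\Delta u+\dv(u\otimes u)+\nabla p=f &\text{in }(0,T)\times\Omega,\\
\dv u=0 &\text{in }(0,T)\times\Omega,\\
u=h\,\nu &\text{on }(0,T)\times\partial\Omega .
\end{array}\right.
\end{equation}
The force $f\in C^\infty([0,T]\times\overline\Omega)$ is given. The state is the velocity $u$, and the control is the scalar function $h$, supported in $\Gamma$. This models a porous wall through which fluid is injected or removed, but along which it cannot slide.

\subsection{Functional setting}
For an interval $I\subset(0,T)$, put $Q_I=I\times\Omega$ and $\Sigma_I=I\times\partial\Omega$. The spaces of states, trajectories and controls are
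\begin{align*}
V&=\{u\in H^1_0(\Omega)^d:\ \dv u=0\},\qquad \|u\|_V=\|\nabla u\|_{L^2},\\
X(I)&=\{u\in L^2(I;H^2(\Omega)^d)\cap H^1(I;L^2(\Omega)^d):\ \dv u=0\},\\
\cU(I)&=\Big\{h\in C_c^\infty(I\times\Gamma):\ \int_\Gamma h(t)=0\text{ for all }t\Big\}.
\end{align*}
We include $\sup_I\|u(t)\|_{H^1}$ in the norm of $X(I)$. Then, with $C$ independent of $I$,
\begin{equation}\label{emb}
\|u\|_{L^{10}(Q_I)}+\|\nabla u\|_{L^{10/3}(Q_I)}+\|u\|_{L^6(\Sigma_I)}\le C\|u\|_{X(I)} .
\end{equation}
The first two bounds are Gagliardo--Nirenberg inequalities. The third follows from $\int_{\partial\Omega}|u|^6\le C\|u\|_{L^{10}}^5\|u\|_{H^1}$.

A \emph{strong solution} on $I$ is a field $u\in X(I)$ which satisfies the first line of \eqref{NS} for some $p\in L^2(I;H^1)$, whatever its boundary values. A \emph{solution of \eqref{NS}} also satisfies the third line. The letter $p$ stands for a pressure which may change from one equation to the next. For a matrix field $G$, we write $(\dv G)_i=\sum_l\partial_lG_{il}$ and $G:\nabla\varphi=\sum_{i,l} G_{il}\partial_l\varphi_i$.

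\subsection{Assumptions on the geometry}
The target $\ub\in X(0,T)$ is a solution of \eqref{NS} with $h=0$. Throughout the paper, one of the following two assumptions holds.

\smallskip\noindent
(H$_{\rm dom}$) $\Omega$ is a bounded connected open subset of $\R^d$ with $C^\infty$ boundary. The set $\Gamma$, the force $f$ and the target $\ub$ are arbitrary.

\smallskip\noindent
(H$_{\rm ch}$) $\Omega=\T^{d-1}\times(0,L)$ with $\T=\R/2\pi\Z$, and the pressure is periodic. The set $\Gamma$ contains the wall $\{x_d=L\}$, and $f=\ub=0$.

\subsection{Main results}
We first recall what the first two orders of the expansion around rest are known to give.

\smallskip\noindent\textbf{First order.}
Let $\varphi\in V$ satisfy $-\Delta\varphi=\lambda\varphi$. Since $\nu\cdot\partial_\nu\varphi=\dv\varphi=0$ on $\partial\Omega$, every solution $v$ of the Stokes system with $v=h\nu$ on the boundary satisfies
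\[
\frac{d}{dt}\int_\Omega v\cdot\varphi=-\lambda\int_\Omega v\cdot\varphi ,
\]
whatever $h$ is. We call $\varphi$ a lost direction. In the channel, all the shear flows $\sin(n\pi x_d/L)e_1$ are lost. In a disc or a ball, so are the infinitely many eigenfunctions of the form $g(|x|)(x_1e_2-x_2e_1)$. In the two-dimensional channel, the Stokes system is null controllable on the orthogonal complement of the shear flows \cite{CMR18}.

\smallskip\noindent\textbf{Second order.}
In the same channel, with a control on a whole wall, Chowdhury and Ervedoza \cite{CE19} used the quadratic term to act on any finite number of shear modes. They deduced local open-loop stabilization at any exponential rate. Whether the fluid can be brought exactly to rest was left open.

\smallskip
Our first theorem answers this question, and treats all smooth bounded domains as well.

\begin{thm}\label{thm:local}
Assume {\rm(H$_{\rm dom}$)} or {\rm(H$_{\rm ch}$)}. For every $m\in\N$ and $\eta>0$, there is $\delta_0>0$ with the following property. If $u_0\in V$ and $\|u_0-\ub(0)\|_V\le\delta_0$, there is $h\in\cU(0,T)$ with $\|h\|_{C^m}\le\eta$ such that the solution of \eqref{NS} with $u(0)=u_0$ exists on $(0,T)$ and satisfies $u(T)=\ub(T)$.
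\end{thm}

The second theorem concerns large data. Its first part says that a normal control reaches $\ub$ whenever a full vector control does.

\begin{thm}\label{thm:global}
Assume {\rm(H$_{\rm dom}$)} or {\rm(H$_{\rm ch}$)}, and let $u_0\in V$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] For some $T_1<T$, there is a strong solution $U$ on $(0,T_1)$ which vanishes on $\partial\Omega\setminus\Gamma$ and satisfies $U(0)=u_0$ and $U(T_1)=\ub(T_1)$.
\item[(b)] $\Gamma=\partial\Omega$.
\end{itemize}
Then there is $h\in\cU(0,T)$ such that the solution of \eqref{NS} with $u(0)=u_0$ exists on $(0,T)$ and satisfies $u(T)=\ub(T)$.
\end{thm}

\begin{rem}
The time $T$ is arbitrary in both theorems. We do not claim that (a) holds for all $u_0$ and all $\Gamma$, which is a form of J.-L.~Lions' problem. The restrictions on $\Gamma$ and $\ub$ in (H$_{\rm ch}$) are used only in Proposition~\ref{prop:lin}, a linear statement about vector controls.
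\end{rem}

Our starting point is an idea of Bournissou \cite{B22} for the bilinear Schr\"odinger equation. To move by an amount $\eps$ along a lost direction, she keeps the time fixed and uses controls that vary at a frequency equal to a negative power of $\eps$. The scaling makes one nonlinear term dominant, with an error $O(\eps^{1+s})$, while the control remains $O(\eps^s)$. The much larger first-order response must then be removed without spoiling this motion. In \cite{B22} the dominant term is cubic, the lost space has finite dimension, and Brouwer's theorem concludes. Here the argument runs as follows.
\begin{itemize}
\item A state of size $\eps$ is steered to zero, for the linearized system, by a vector boundary control. The normal part of this control is admissible.
\item Its tangential part is replaced by normal travelling waves of wave number $k$, where $k$ is a small negative power of $\eps$.
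\begin{itemize}
\item[$\triangleright$] The quadratic term of these waves concentrates on the wall and reproduces the tangential part, up to a relative error which is a power of $1/k$.
\item[$\triangleright$] Their first-order response is smaller than every power of $1/k$ shortly after they are switched off.
\end{itemize}
\item This turns a state of size $\eps$ into one of size $\eps^{1+s}$. We iterate on shrinking time intervals, in place of a fixed point argument.
\end{itemize}
No controllability property of the linearized system with normal controls is used.

Section~\ref{sec:iter} contains the iteration, and Section~\ref{sec:toy} the computation for a flat wall. Section~\ref{sec:wp} collects the facts on well-posedness and vector controls. Section~\ref{sec:exp} estimates the expansion of the solution, and Section~\ref{sec:motion} proves the two theorems.

\subsection{State of the art}\leavevmode

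\smallskip\noindent\textbf{Controllability of the Navier--Stokes equations.}

\emph{Vector controls.} Local exact controllability to trajectories with no-slip walls is due to Imanuvilov \cite{I01} and to Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FGIP04}. Small-time global results hold when there is no uncontrolled boundary \cite{CF96,FI99}, and with Navier conditions on the uncontrolled boundary \cite{CMS20}.

\emph{Fewer components.} For an interior force, local null controllability holds with one vanishing component \cite{CG13}. Coron and Lissy \cite{CL14} obtained it with two vanishing components in dimension three, by the return method. These results do not apply to \eqref{NS}, because enlarging the domain and taking traces produces all the components of the boundary velocity.

\emph{Normal controls.} For linear fluid models, normal controls lead to unique continuation problems with a boundary condition on the pressure, whose answer depends on the domain \cite{LZ96,OP99}. For linearized channel flows, see \cite{Ba07,CMR18}, and \cite{K26} for a recent design with both wall components. For the nonlinear system, the closest result that we know is \cite{CE19}. We know of no earlier exact controllability theorem for \eqref{NS}.

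\smallskip\noindent\textbf{Recovering directions through the nonlinearity.}
The power series method is presented in \cite[Chapter~8]{C07}. Beauchard and Marbach \cite{BM20} recovered infinitely many directions at second order, for a parabolic equation with a specially designed nonlinearity. Iterations on shrinking time intervals go back, for parabolic equations, to Lebeau and Robbiano \cite{LR95}; see the notes \cite{M26}.

It is known in fluid mechanics that a travelling wave of blowing and suction pumps fluid in the direction opposite to its motion \cite{MKSK06,HF09}. This is the mechanism we use. Producing new controls from oscillations and the quadratic term is the principle of Agrachev and Sarychev \cite{AS05}. Prescribing a mean stress by a sum of non-resonant waves is familiar from convex integration \cite{DS13}.

\section{Iteration of control variations}\label{sec:iter}

The next definition is a version of the approximately reachable vectors of \cite{B22} which is uniform in the direction. It asks for no continuity with respect to the state, but it specifies the dependence on time.

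\begin{defi}\label{def:var}
The trajectory $\ub$ has \emph{superlinear control variations} if there are an integer $M\ge1$ and a compact set $K_*\subset\Gamma$ such that, for each $m\in\N$, there are $s,C>0$ with the following property. Let
\[
0<\sigma\le1,\qquad I=(t_0,t_0+4\sigma)\subset(T/2,T),\qquad 0<\eps\le e^{-C/\sigma^M}.
\]
For every $v_0\in V$ with $\|v_0\|_V\le\eps$, there is $h\in\cU(I)$, supported in $I\times K_*$, such that the solution of \eqref{NS} with $u(t_0)=\ub(t_0)+v_0$ exists on $I$ and
\begin{equation}\label{step}
\|(u-\ub)(t_0+4\sigma)\|_V\le\eps^{1+s},\qquad \|h\|_{C^m}\le\eps^{1/4}.
\end{equation}
\end{defi}

\begin{prop}\label{prop:iter}
If $\ub$ has superlinear control variations, the conclusion of Theorem~\ref{thm:local} holds.
\end{prop}

\begin{proof}
We use the classical stability estimate \eqref{lip} recalled below. Set
\[
T'=3T/4,\qquad t_n=T'-1/n,\qquad 4\sigma_n=t_{n+1}-t_n,\qquad \eps_n=\exp(-n^{2M+1}).
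\]
Let $s_j,C_j$ be the constants of Definition~\ref{def:var} for $m=j$. We have $\sigma_n^{-M}=O(n^{2M})$ and $\log\eps_{n+1}/\log\eps_n\to1$. Hence there is a strictly increasing sequence $(n_j)$ such that
\[
t_n>T/2,\qquad \eps_n\le e^{-C_j/\sigma_n^M},\qquad \eps_n^{1+s_j}\le\eps_{n+1}\qquad\text{for all }n\ge n_j .
\]
We may assume $m\ge2$ and $\eta$ small. Choose $n_*\ge n_m$ with $\sum_{n\ge n_*}\eps_n^{1/4}\le\eta$, and use no control on $(0,t_{n_*})$. If $\delta_0$ is small, \eqref{lip} gives $\|(u-\ub)(t_{n_*})\|_V\le\eps_{n_*}$.

For $n\ge n_*$, let $j(n)\ge m$ be the largest $j$ with $n_j\le n$. By induction, Definition~\ref{def:var} with $m=j(n)$ gives $h_n\in\cU(t_n,t_{n+1})$ such that
\[
\|(u-\ub)(t_{n+1})\|_V\le\eps_{n+1},\qquad \|h_n\|_{C^{j(n)}}\le\eps_n^{1/4}.
\]
Since $j(n)\to\infty$, the series $h=\sum h_n$ converges in every $C^j$. Its sum is supported in $[t_{n_*},T']\times K_*$, so $h\in\cU(0,T)$, and $\|h\|_{C^m}\le\eta$. By \eqref{lip}, the corresponding solution belongs to $X(0,T)\subset C([0,T];H^1)$. By uniqueness, it is the one constructed step by step on $(0,T')$. Thus $u(T')=\ub(T')$, and $u=\ub$ afterwards.
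\end{proof}

\section{A toy-model: a travelling wave on a flat wall}\label{sec:toy}

Let $\tau,\nu$ be orthonormal vectors and let $\kappa>0$. Let $\mu=\alpha+i\beta$ be the square root of $\kappa^2+i$ with positive real part. Then $\beta>0$ and $\alpha^2=\kappa^2+\beta^2>\kappa^2$. For $Y\ge0$, define
\begin{equation}\label{profile}
F(Y)=\mu e^{-\kappa Y}-\kappa e^{-\mu Y},\qquad B(Y)=F'(Y)\,\tau-i\kappa F(Y)\,\nu .
\end{equation}

\begin{lem}\label{lem:flat}
One has $B(0)\cdot\tau=0$ and
\begin{gather}
(i+\kappa^2-\partial_Y^2)B+(i\kappa\tau+\nu\,\partial_Y)(\mu e^{-\kappa Y})=0,\label{flat1}\\
c(\kappa):=\frac12\re\int_0^\infty(B\cdot\tau)\,\overline{(B\cdot\nu)}\,dY
=\frac{\kappa^2\beta(\alpha-\kappa)(2\alpha+\kappa)}{4\alpha(\alpha+\kappa)}>0 .\label{flat2}
\end{gather}
\end{lem}

\begin{proof}
Since $F'=\kappa\mu(e^{-\mu Y}-e^{-\kappa Y})$, we have $F'(0)=0$ and
\[
B=-\kappa\mu e^{-\kappa Y}(\tau+i\nu)+\kappa e^{-\mu Y}(\mu\tau+i\kappa\nu).
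\]
The operator $i+\kappa^2-\partial_Y^2$ multiplies the first term by $i$ and annihilates the second. This gives \eqref{flat1}. Next, $c(\kappa)=-\frac\kappa2\im\int_0^\infty F'\overline F$, and
\[
\int_0^\infty F'\overline F=\kappa\mu\Big(\frac{\bar\mu}{\mu+\kappa}-\frac{\kappa}{2\alpha}-\frac{\bar\mu}{2\kappa}+\frac{\kappa}{\kappa+\bar\mu}\Big).
\]
Using $|\mu|^2=2\alpha^2-\kappa^2$ and $|\mu+\kappa|^2=2\alpha(\alpha+\kappa)$, the imaginary part is
\[
\kappa\beta\Big(\frac{\kappa^2+2\alpha\kappa-|\mu|^2}{|\mu+\kappa|^2}-\frac\kappa{2\alpha}\Big)
=-\frac{\kappa\beta(\alpha-\kappa)(2\alpha+\kappa)}{2\alpha(\alpha+\kappa)} .\qedhere
\]
\end{proof}

Here is the meaning of the lemma. In the half-space $Y=x\cdot\nu>0$, the field $w=\re(e^{i(\kappa\tau\cdot x+t)}B(Y))$ solves the Stokes system and is normal at the wall. At second order it drives a mean flow $m(Y)\tau$ with
\[
m''=\partial_Y\langle (w\cdot\tau)(w\cdot\nu)\rangle,\qquad m(0)=0,
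\]
where the brackets denote the average over a period. The bounded solution tends to $c(\kappa)$ as $Y\to\infty$. Seen from outside the layer, the wall therefore slides with velocity $c(\kappa)\tau$. Reversing the wave reverses this velocity, so the quadratic term acts in both directions.

\section{Well-posedness and controllability with vector controls}\label{sec:wp}

For $U\in X(0,T)$, the linearized operator is
\[
\mathcal L_Uz=\partial_tz-\Delta z+\dv(U\otimes z+z\otimes U).
\]
In this section and the next, $I=(t_0,t_1)\subset(0,T)$, and constants do not depend on $I$.

\subsection{Well-posedness}
\begin{prop}\label{prop:wp}\leavevmode
\begin{itemize}
\item[(i)] Given $u(t_0)\in V$ and $h\in\cU(I)$, system \eqref{NS} has a unique maximal solution. It belongs to $X(I)$ if its space-time $L^5$ norm stays bounded. Moreover, $\ub$ is smooth on $(0,T]\times\overline\Omega$.
\item[(ii)] If $\ell\in X(I)$ is small enough, there is a strong solution $u$ on $I$ with the same initial and boundary values as $\ub+\ell$, and $\|u-\ub\|_{X(I)}\le C\|\ell\|_{X(I)}$. In particular, the solution of \eqref{NS} exists on $I$ and satisfies
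\begin{equation}\label{lip}
\|u-\ub\|_{X(I)}\le C\big(\|(u-\ub)(t_0)\|_V+\|h\|_{C^2}\big)
\end{equation}
when the right-hand side is small enough.
\item[(iii)] If $u$ and $U$ are strong solutions on $I$ which vanish on $\Sigma_I$, then
\begin{equation}\label{smooth}
\|(u-U)(t_1)\|_V\le C|I|^{-1}\|u-U\|_{L^2(Q_I)},
\end{equation}
where $C$ depends only on $\Omega$ and on bounds for $\|u\|_{L^5(Q_I)}$ and $\|U\|_{X(I)}$.
\end{itemize}
\end{prop}

\begin{proof}
These facts belong to the classical theory of strong solutions \cite{H80,T84}, and we recall the estimate behind them. Let $A$ be the Stokes operator. For $z\in H^2\cap V$,
\[
\|u\cdot\nabla z\|_{L^2}+\|z\cdot\nabla U\|_{L^2}\le C\|u\|_{L^5}\|z\|_V^{2/5}\|Az\|_{L^2}^{3/5}+C\|U\|_{H^2}\|z\|_V .
\]
Hence a solution of $\partial_tz-\Delta z+u\cdot\nabla z+z\cdot\nabla U+\nabla p=R$ with values in $V$ satisfies
\begin{equation}\label{energy}
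\frac d{dt}\|z\|_V^2+\|Az\|_{L^2}^2\le C\big(\|u\|_{L^5}^5+\|U\|_{H^2}^2\big)\|z\|_V^2+C\|R\|_{L^2}^2 .
\end{equation}
As $h$ has mean zero, $h\nu$ has a smooth divergence-free lifting, with norm at most $C\|h\|_{C^2}$ in $X(I)$. After subtracting it, \eqref{energy} gives the continuation criterion in (i). It also gives solvability in $X(I)$ for $\mathcal L_U$, and (ii) follows by a contraction argument using \eqref{emb}. For (iii), take $z=u-U$ and $R=0$, and multiply \eqref{energy} by $(t-t_0)^2$. Then use $2(t-t_0)\|z\|_V^2\le(t-t_0)^2\|Az\|_{L^2}^2+\|z\|_{L^2}^2$ and Gronwall's lemma.
\end{proof}

\subsection{The adjoint system}
Errors will be measured in $L^5(Q_I)$, by duality with
\begin{equation}\label{adj}
-\partial_t\varphi-\Delta\varphi-(\nabla\varphi+\nabla\varphi^{\top})U+\nabla\Pi=\zeta,\quad \dv\varphi=0,\quad \varphi|_{\Sigma_I}=0,\quad \varphi(t_1)=0,
\end{equation}
where $\int_\Omega\Pi(t)=0$.

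\begin{lem}\label{lem:adj}
Let $U\in X(0,T)$ and $\zeta\in L^2(Q_I)$. System \eqref{adj} has a unique solution $\varphi\in X(I)$. For $q\in\{5/4,2\}$ and $1/q^*=1/q-1/5$,
\begin{equation}\label{maxreg}
\|\partial_t\varphi\|_{L^q(Q_I)}+\|\varphi\|_{L^q(I;W^{2,q})}+\|\Pi\|_{L^q(I;W^{1,q})}+\|\nabla\varphi\|_{L^{q^*}(Q_I)}\le C\|\zeta\|_{L^q(Q_I)},
\end{equation}
with $C=C(\Omega,T,U)$. Suppose that $z\in X(I)$ satisfies $z(t_0)=0$ and $\mathcal L_Uz+\nabla p+\dv G=R$, with $G\in L^2(I;H^1)$ and $R\in L^2(Q_I)$. Then
\begin{equation}\label{dual}
\int_{Q_I}z\cdot\zeta=\int_{Q_I}(G:\nabla\varphi+R\cdot\varphi)+\int_{\Sigma_I}z\cdot(\partial_\nu\varphi-\Pi\nu).
\end{equation}
\end{lem}

\begin{proof}
For $U=0$, the bound on the first three terms is the maximal $L^q$ regularity of the Stokes system, valid for $1<q<\infty$. See \cite{S77,GS91}, and \cite{FGK21} for the periodic channel. The fourth term is bounded by the parabolic Sobolev embedding \cite[Chapter~II, Lemma~3.3]{LSU68}. The constants are uniform in $I$, as one sees by extending $\varphi$ by zero for $t>t_1$.

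For general $U$, let $\mathcal K\zeta=(\nabla\varphi_0+\nabla\varphi_0^\top)U$, where $\varphi_0$ is the solution for $U=0$. We must invert $1-\mathcal K$ on $L^q(Q_I)$. For every interval $J\subset I$, H\"older's inequality gives
\[
\|\mathcal K\zeta\|_{L^q(Q_J)}\le C\|U\|_{L^5(Q_J)}\|\zeta\|_{L^q(Q_I)} .
\]
Split $(0,T)$ into finitely many intervals on which this factor is at most $1/2$. Since $\mathcal K\zeta(t)$ depends only on later values of $\zeta$, the operator $1-\mathcal K$ is block triangular with invertible diagonal blocks. This proves \eqref{maxreg}. Identity \eqref{dual} is an integration by parts.
\end{proof}

Since $\varphi$ is divergence-free and vanishes on the boundary,
\begin{equation}\label{bdry}
\partial_l\varphi_i=\nu_l\,\partial_\nu\varphi_i\quad\text{and}\quad\nu\cdot\partial_\nu\varphi=0\qquad\text{on }\partial\Omega .
\end{equation}

\subsection{Null controllability of the linearized system with a vector control}
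\begin{prop}\label{prop:lin}
There are a compact set $K\subset\Gamma$, an integer $M\ge1$ and $C>0$ with the following property. For $I=(t_0,t_0+\sigma)\subset(T/2,T)$ with $\sigma\le1$, and for $v_0\in V$, there is $v\in X(I)$ which vanishes on $I\times(\partial\Omega\setminus K)$ and satisfies
\[
\mathcal L_{\ub}v+\nabla p=0,\qquad v(t_0)=v_0,\qquad v(t_0+\sigma)=0,\qquad \|v\|_{X(I)}\le e^{C/\sigma^M}\|v_0\|_V .
\]
\end{prop}

\begin{proof}
Under (H$_{\rm dom}$), push the boundary outwards on a small compact set $K\subset\Gamma$. This gives a smooth connected domain $\widetilde\Omega\supset\Omega$ and a ball $\omega\subset\widetilde\Omega\setminus\overline\Omega$. Under (H$_{\rm ch}$), take $K=\{x_d=L\}$, $\widetilde\Omega=\T^{d-1}\times(0,2L)$ and $\omega=\T^{d-1}\times(L,2L)$. Extend $v_0$ and $\ub$ by zero. On $[T/2,T]$, the extension of $\ub$ is divergence-free and Lipschitz in $(t,x)$.

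The solutions of \eqref{adj} in $\widetilde\Omega$, with $U=\ub$, $\zeta=0$ and arbitrary final data, satisfy
\begin{equation}\label{obs}
\|\varphi(t_0)\|_{L^2(\widetilde\Omega)}\le e^{C/\sigma^M}\|\varphi\|_{L^2(I\times\omega)} .
\end{equation}
For the channel, this is proved in Appendix~\ref{app}. For a bounded domain, it is the usual consequence, with $M=4$, of the Carleman estimate \cite[Theorem~1]{FGIP04}. Indeed, that estimate applies when $U$ and $\partial_tU$ are bounded. On $(0,\sigma)$, its weights are exponentials of bounded multiples of $\mathsf s\,t^{-4}(\sigma-t)^{-4}$, and it holds for $\mathsf s\ge\mathsf s_0(\sigma^4+\sigma^8)$. For $\sigma\le1$, its other constants depend only on $\widetilde\Omega$, $\omega$ and the bounds on $U$. One takes the smallest $\mathsf s$ and uses the energy inequality.

By duality, \eqref{obs} gives a force in $L^2(I\times\omega)$, of norm at most $e^{C/\sigma^M}\|v_0\|_{L^2}$, which steers $v_0$ to zero for $\mathcal L_{\ub}$ in $\widetilde\Omega$ with the no-slip condition. Estimate \eqref{energy} bounds the solution in the norm of $X$. Its restriction to $\Omega$ is the required $v$.
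\end{proof}

\section{Error estimates for oscillating normal controls}\label{sec:exp}

\subsection{Phases and amplitudes}
A \emph{family of phases} is a finite family $(O_j,\theta_j)$, where $O_j$ is open and relatively compact in $\Gamma$ and $\theta_j\in C^\infty(\partial\Omega;\R)$. We require that the compact sets $\{|\nabla\theta_j(x)|:x\in\overline{O_j}\}$ be pairwise disjoint and not contain $0$. We write
\[
\kappa_j=|\nabla\theta_j|,\qquad \tau_j=\nabla\theta_j/\kappa_j .
\]
\emph{Amplitudes} are real functions $a_j\in C_c^\infty(I\times O_j)$. We set $|a|_n=\sum_j\|a_j\|_{C^n}$. In view of Section~\ref{sec:toy}, the tangential velocity they should produce is
\[
S(a)=\sum_ja_j^2\,c(\kappa_j)\,\tau_j .
\]

\begin{lem}\label{lem:dec}
For each compact set $K'\subset\Gamma$, there is a family of phases with the following property. Let $g$ be a smooth tangent field with compact support in $I\times K'$. Let $\varrho\in C_c^\infty(I)$ satisfy $\varrho g=g$, and let $\lambda>0$. Then there are amplitudes, vanishing for $t\notin\supp\varrho$, such that
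\[
S(a)=g,\qquad |a|_n\le C_n\big(\lambda^{-1}\|g\|_{C^n}+\lambda\|\varrho\|_{C^n}\big)\quad\text{for all }n .
\]
\end{lem}

\begin{proof}
Cover $K'$ by finitely many open sets whose closures lie in coordinate charts of $\Gamma$. On each of them, the gradients of the $d-1$ coordinates form a frame. List these sets and coordinates as $(O_j,\theta_j)_{1\le j\le J}$, with $\theta_j$ extended smoothly to $\partial\Omega$. A partition of unity gives fixed fields $b_j\in C_c^\infty(O_j)$ such that $g=\sum_{j\le J}(g\cdot b_j)\tau_j$ for every $g$ as in the statement.

Add the pairs $(O_{J+j},\theta_{J+j})=(O_j,-\theta_j)$. Then multiply the $2J$ phases by positive constants so that the ranges of the $\kappa_j$ become disjoint. This does not change the $\tau_j$, and $\tau_{J+j}=-\tau_j$. Choose $\chi_j\in C_c^\infty(O_j)$ equal to $1$ on $\supp b_j$, and set
\[
a_j=\frac{\lambda^{-1}g\cdot b_j+\lambda\varrho\chi_j}{2\sqrt{c(\kappa_j)}},\qquad
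a_{J+j}=\frac{\lambda^{-1}g\cdot b_j-\lambda\varrho\chi_j}{2\sqrt{c(\kappa_{J+j})}} .
\]
Then $a_j^2c(\kappa_j)-a_{J+j}^2c(\kappa_{J+j})=g\cdot b_j$, and the bounds are immediate.
\end{proof}

\subsection{The boundary layer}
Fix a family of phases, amplitudes $a$, and $k\ge1$. Let $y$ be the distance to $\partial\Omega$. In a collar $\{y<y_0\}$, put $\nu=\nabla y$, and extend $\theta_j$ and $a_j$ so that they are constant along normal lines. Then $\nabla\theta_j\cdot\nabla y=0$. Define $\kappa_j$ and $\tau_j$ above $O_j$ by the same formulas as before. For $y_0$ small, the ranges of the $\kappa_j$ stay at positive distance from each other and from $0$.

Let $\mu_j(x)$, $F_j(x,Y)$ and $B_j(x,Y)$ be given by Section~\ref{sec:toy} with $(\kappa,\tau,\nu)=(\kappa_j(x),\tau_j(x),\nu(x))$. Let $\chi_0\in C_c^\infty([0,y_0))$ be equal to $1$ near $0$. With $\Phi_j=k\theta_j+k^2t$, define
\begin{align*}
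W&=k^{-1/2}\re\sum_j\dv\Big[\chi_0(y)\,a_j\,e^{i\Phi_j}F_j(x,ky)\,(\tau_j\otimes\nu-\nu\otimes\tau_j)\Big],\\
P&=k^{3/2}\re\sum_j\chi_0(y)\,a_j\,e^{i\Phi_j}\mu_je^{-\kappa_jky} .
\end{align*}
The matrix in brackets is antisymmetric, so $\dv W=0$. Hence the oscillating control
\[
h_k=W\cdot\nu|_{\partial\Omega}
\]
belongs to $\cU(I)$. It has the form $h_k=\re(e^{ik^2t}H_k)$, with
\begin{equation}\label{hk}
\|\partial_t^nH_k\|_{L^\infty}\le C_n|a|_{n+1}k^{1/2},\qquad \|h_k\|_{C^n}\le C_n|a|_{n+1}k^{2n+1}.
\end{equation}
Until Proposition~\ref{prop:nl}, constants may depend on the phases, but not on $a$ or $k$.

\begin{lem}\label{lem:layer}
Let $R=\partial_tW-\Delta W+\nabla P$. Let $\varphi\in W^{2,5/4}(\Omega)^d$ be divergence-free and vanish on $\partial\Omega$, and write $\|\varphi\|$ for its norm in this space. At every time,
\begin{align}
\|W-h_k\nu\|_{L^\infty(\partial\Omega)}&\le C|a|_1k^{-1/2},\label{L0}\\
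\Big|\int_\Omega R\cdot\varphi\Big|&\le C|a|_3k^{-1/2}\|\varphi\|,\label{L1}\\
\big\||W|\,|\nabla\varphi|\big\|_{L^{5/4}(\Omega)}&\le C|a|_1k^{-3/10}\|\varphi\|,\label{L2}\\
\Big|\int_\Omega W\otimes W:\nabla\varphi-\int_{\partial\Omega}S(a)\cdot\partial_\nu\varphi\Big|&\le C|a|_1^2k^{-1/5}\|\varphi\| .\label{L3}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: Pointwise bounds.}
There is $c_0>0$ such that $F_j$, $B_j$, $e^{-\kappa_jY}$ and each of their derivatives in $(x,Y)$ are $O(e^{-c_0Y})$. For a scalar function $\psi$,
\[
\dv[\psi(\tau_j\otimes\nu-\nu\otimes\tau_j)]=(\nu\cdot\nabla\psi)\tau_j-(\tau_j\cdot\nabla\psi)\nu+\psi\dv(\tau_j\otimes\nu-\nu\otimes\tau_j).
\]
Therefore $W=W^0+W^1$, where
\[
W^0=k^{1/2}\re\sum_j\chi_0a_je^{i\Phi_j}B_j(x,ky),\qquad W^1=k^{-1/2}\re\sum_je^{i\Phi_j}D_j(t,x,ky).
\]
Here $D_j$ does not depend on $k$, and its derivatives of order $n$ are $O(|a|_{n+1}e^{-c_0Y})$. Since $B_j(x,0)$ is normal, \eqref{L0} follows.

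Because $\nabla\theta_j\cdot\nabla y=0$, the coefficient of $k^{5/2}$ in $R$ is a sum of multiples of the left-hand side of \eqref{flat1}. So it vanishes, and
\begin{equation}\label{point}
|W|\le C|a|_1k^{1/2}e^{-c_0ky},\qquad |R|\le C|a|_3k^{3/2}e^{-c_0ky}.
\end{equation}

\emph{Step 2: Linear terms.}
Identify the collar with $\partial\Omega\times(0,y_0)$. The trace theorem, integration in $y$ and H\"older's inequality give
\begin{equation}\label{tr}
\begin{gathered}
\|\nabla\varphi(\cdot,y)\|_{L^{5/4}(\partial\Omega)}\le C\|\varphi\|,\qquad \|\varphi(\cdot,y)\|_{L^1(\partial\Omega)}\le Cy\|\varphi\|,\\
\|\nabla\varphi(\cdot,y)-\nabla\varphi(\cdot,0)\|_{L^1(\partial\Omega)}\le Cy^{1/5}\|\varphi\| .
\end{gathered}
\end{equation}
Together with \eqref{point}, the second bound gives the power $k^{3/2-2}$ in \eqref{L1}. The first gives the power $k^{1/2-4/5}$ in \eqref{L2}.

\emph{Step 3: Oscillating quadratic terms.}
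The terms of $W\otimes W$ which contain $W^1$ are $O(|a|_1^2e^{-c_0ky})$. They contribute $O(|a|_1^2k^{-1}\|\varphi\|)$ to \eqref{L3}. The remaining part is
\[
W^0\otimes W^0=\frac k2\re\sum_{j,l}\chi_0^2a_ja_l\Big(B_j\otimes\overline{B_l}\,e^{ik(\theta_j-\theta_l)}+B_j\otimes B_l\,e^{ik(\theta_j+\theta_l)+2ik^2t}\Big).
\]
Let $\vartheta$ be $\theta_j+\theta_l$, or $\theta_j-\theta_l$ with $j\ne l$. By the separation of the $\kappa_j$, the quantity $|\nabla\vartheta|$ is bounded below on the support of $\chi_0a_ja_l$. Integrate by parts once, using
\[
e^{ik\vartheta}=(ik)^{-1}|\nabla\vartheta|^{-2}\,\nabla\vartheta\cdot\nabla e^{ik\vartheta}.
\]
As $\nabla\vartheta\cdot\nabla y=0$, there is no boundary term, and no derivative falls on the variable $ky$. Each such term therefore contributes at most
\[
C|a|_1^2\int_\Omega e^{-c_0ky}\big(|\nabla\varphi|+|\nabla^2\varphi|\big)\le C|a|_1^2k^{-1/5}\|\varphi\| .
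\]

\emph{Step 4: The mean stress.}
We are left with $\frac k2\sum_j\int_\Omega\chi_0^2a_j^2\re(B_j\otimes\overline{B_j})(x,ky):\nabla\varphi$. In collar coordinates, replace $\chi_0$, the Jacobian, the first argument of $B_j$, and $\nabla\varphi$ by their values at $y=0$, and extend the integral to all $y>0$. By \eqref{tr}, the error is $O(|a|_1^2k^{-1/5}\|\varphi\|)$. By \eqref{bdry}, the result equals
\[
\sum_j\int_{\partial\Omega}a_j^2\,(\tau_j\cdot\partial_\nu\varphi)\ \frac12\re\int_0^\infty(B_j\cdot\tau_j)\overline{(B_j\cdot\nu)}\,dY .
\]
By \eqref{flat2}, this is $\int_{\partial\Omega}S(a)\cdot\partial_\nu\varphi$.
\end{proof}

\subsection{The first-order term}
Given $U\in X(0,T)$, let $w\in X(I)$ be the solution of
\[
\mathcal L_Uw+\nabla p=0,\qquad w|_{\Sigma_I}=h_k\nu,\qquad w(t_0)=0 .
\]

\begin{lem}\label{lem:first}
One has
\begin{equation}\label{wW}
\|w-W\|_{L^5(Q_I)}\le C|a|_3k^{-3/10}.
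\end{equation}
Suppose in addition that $U=\ub$, that $I=(t_0,t_0+4\sigma)\subset(T/2,T)$ with $\sigma\le1$, and that $a$ is supported in $\{t<t_0+2\sigma\}$. Then, with $J=(t_0+3\sigma,t_0+4\sigma)$ and for every $N\ge1$,
\begin{equation}\label{tail}
\|w\|_{L^2(Q_J)}\le C_N\sigma^{-N}|a|_{N+1}k^{1/2-2N}.
\end{equation}
\end{lem}

\begin{proof}
The field $z=w-W$ satisfies
\[
\mathcal L_Uz+\nabla p+\dv(U\otimes W+W\otimes U)=-R,\qquad z|_{\Sigma_I}=h_k\nu-W,\qquad z(t_0)=0 .
\]
Insert this in \eqref{dual}. By \eqref{L0}--\eqref{L2}, the trace theorem, and \eqref{maxreg} with $q=5/4$, we get $|\int z\cdot\zeta|\le C|a|_3k^{-3/10}\|\zeta\|_{L^{5/4}}$. This proves \eqref{wW}.

For \eqref{tail}, let $\zeta\in L^2(Q_I)$ be supported in $Q_J$, and let $I_n=(t_0,t_0+3\sigma-n\sigma/N)$. We claim that
\[
\|\partial_t^n\varphi\|_{X(I_n)}+\|\partial_t^n\Pi\|_{L^2(I_n;H^1)}\le C_N\sigma^{-n}\|\zeta\|_{L^2},\qquad 0\le n\le N .
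\]
For $n=0$, this is \eqref{maxreg} with $q=2$. For $n\ge1$, take a cutoff $\varrho_n(t)$ equal to $1$ on $I_n$, vanishing near the right end of $I_{n-1}$, with $|\varrho_n'|\le C_N/\sigma$. Then $\varrho_n\partial_t^n\varphi$ solves \eqref{adj} on $I_{n-1}$. Its source consists of $-\varrho_n'\partial_t^n\varphi$ and of products of $\nabla\partial_t^i\varphi$, $i<n$, with time derivatives of $\ub$, which are bounded. By the induction hypothesis, this source is $O(\sigma^{-n}\|\zeta\|_{L^2})$ in $L^2$. The claim follows from \eqref{maxreg}; difference quotients justify the differentiation.

By \eqref{dual} and \eqref{bdry},
\[
\int_{Q_I}w\cdot\zeta=-\re\int_{\Sigma_I}e^{ik^2t}H_k\,\Pi .
\]
The function $H_k$ has compact time support in $I_N$. We integrate by parts $N$ times in $t$, and use \eqref{hk} and the claim.
\end{proof}

\subsection{The nonlinear remainder}
The next estimate shows that the control $h_0+h_k$ acts as the vector boundary value $h_0\nu+S(a)$. It does not require $h_k$ to be small.

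\begin{prop}\label{prop:nl}
Let $U\in X(0,T)$ be a strong solution. There is $C_0=C_0(\Omega,T,U)$, and for each family of phases there is $C_1$, such that the following holds. Let $v\in X(I)$ satisfy $\mathcal L_Uv+\nabla p=0$ and $(U+v)(t_0)\in V$. Let $h_0\in\cU(I)$, and assume that
\[
E:=\|U+v-h_0\nu-S(a)\|_{L^5(\Sigma_I)}+\|v\|_{L^5(Q_I)}^2+C_1|a|_3^2k^{-1/5}<\frac1{4C_0^2}.
\]
Then the solution of \eqref{NS} with $u(t_0)=(U+v)(t_0)$ and $h=h_0+h_k$ exists on $I$, and
\[
\|u-U-v-w\|_{L^5(Q_I)}\le2C_0E .
\]
\end{prop}

\begin{proof}
Let $I'=(t_0,t)\subset I$ be such that $u\in X(I')$. Put
\[
r=u-U-v-w,\qquad e=v+(w-W)+r,
\]
so that $u-U=W+e$. Then
\[
\mathcal L_Ur+\nabla p+\dv\big((W+e)\otimes(W+e)\big)=0,\qquad r|_{\Sigma_{I'}}=h_0\nu-U-v,\qquad r(t_0)=0 .
\]
Since $S(a)\cdot\nu=0$, identity \eqref{dual} on $I'$ reads
\begin{align*}
\int_{Q_{I'}}r\cdot\zeta={}&\Big(\int_{Q_{I'}}W\otimes W:\nabla\varphi-\int_{\Sigma_{I'}}S(a)\cdot\partial_\nu\varphi\Big)+\int_{Q_{I'}}(W\otimes e+e\otimes W):\nabla\varphi\\
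&+\int_{Q_{I'}}e\otimes e:\nabla\varphi+\int_{\Sigma_{I'}}(h_0\nu+S(a)-U-v)\cdot(\partial_\nu\varphi-\Pi\nu).
\end{align*}
Take $\|\zeta\|_{L^{5/4}}=1$, and use \eqref{maxreg} with $q=5/4$ and $q^*=5/3$. Below, $C'$ may depend on the phases and $C$ does not.
\begin{itemize}
\item By \eqref{L3}, the first term is at most $C'|a|_1^2k^{-1/5}$.
\item By \eqref{L2}, the second is at most $C'|a|_1k^{-3/10}\|e\|_{L^5}\le C'^2|a|_1^2k^{-3/5}+\|e\|_{L^5}^2$.
\item The third is at most $\|e\|_{L^5}^2\|\nabla\varphi\|_{L^{5/3}}\le C\|e\|_{L^5}^2$.
\item By the trace theorem, the fourth is at most $C\|U+v-h_0\nu-S(a)\|_{L^5(\Sigma_I)}$.
\end{itemize}
By \eqref{wW}, we also have $\|e\|_{L^5}^2\le3\|v\|_{L^5}^2+3\|r\|_{L^5}^2+C'|a|_3^2k^{-3/5}$. Thus $\rho(t)=\|r\|_{L^5(Q_{I'})}$ satisfies
\[
\rho(t)\le C_0\big(E+\rho(t)^2\big)
\]
for suitable $C_0$ and $C_1$. The function $\rho$ is continuous, $\rho(t_0)=0$, and $4C_0^2E<1$. Hence $\rho\le2C_0E$ as long as $u$ exists. The $L^5$ norm of $u$ stays bounded, so $u$ exists on $I$ by Proposition~\ref{prop:wp}(i).
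\end{proof}

\section{Recovering the tangential control}\label{sec:motion}

Fix $\chi\in C_c^\infty(\Gamma)$ with $\int_\Gamma\chi=1$. For $g'\in C_c^\infty(I\times\Gamma)^d$, set
\begin{equation}\label{split}
h_0=g'\cdot\nu-\chi\int_\Gamma g'\cdot\nu\ \in\cU(I),\qquad g'_{\rm tan}=g'-(g'\cdot\nu)\nu .
\end{equation}
If $g$ is the trace of a field in $X(I)$, then $\int_{\partial\Omega}g\cdot\nu=0$. Therefore
\begin{equation}\label{split2}
\|g-h_0\nu-g'_{\rm tan}\|_{L^5(\Sigma_I)}\le C\|g-g'\|_{L^5(\Sigma_I)},
\end{equation}
with $C$ depending only on $\Omega$ and $\chi$.

\subsection{Small data: proof of Theorem~\ref{thm:local}}
By Proposition~\ref{prop:iter}, it suffices to prove the following.

\begin{prop}
The trajectory $\ub$ has superlinear control variations.
\end{prop}

\begin{proof}
Let $K$ and $M$ be given by Proposition~\ref{prop:lin}. Fix a compact neighborhood $K'$ of $K$ in $\Gamma$, and the family of phases given by Lemma~\ref{lem:dec}. Let $K_*=K'\cup\supp\chi\cup\bigcup_j\overline{O_j}$. Let $m,\sigma,I,\eps,v_0$ be as in Definition~\ref{def:var}, with a constant $C$ to be chosen large. We write $\lesssim$ for an inequality up to a factor $e^{C'/\sigma^M}$, where $C'$ is independent of $C$, $I$, $\eps$ and $v_0$. The scales are
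\[
\gamma=\frac1{8(111m+58)},\qquad \delta=\eps^\gamma,\qquad k=\delta^{-55}.
\]
For $C$ large, $\delta$ is as small as we wish and $\delta\le\sigma/4$.

\smallskip\noindent\emph{Step 1: A smooth vector control.}
Let $v$ be given by Proposition~\ref{prop:lin} on $(t_0,t_0+\sigma)$, and extended by zero for later times. Then $\|v\|_{X(I)}\lesssim\eps$. In particular $v\in H^1((t_0,\infty)\times\Omega)$, so its trace $g$ lies in $H^{1/2}((t_0,\infty)\times\partial\Omega)$. Extension by zero is bounded in $H^{1/4}$. With \eqref{emb}, we get
\[
\|g\|_{H^{1/4}(\R\times\partial\Omega)}+\|g\|_{L^6(\R\times\partial\Omega)}\lesssim\eps .
\]
Mollify $g$ at scale $\delta$, in local charts in space and with a kernel supported in $[\delta,2\delta]$ in time. The result $g'$ is supported in $[t_0+\delta,t_0+3\sigma/2]\times K'$, and
\[
\|g-g'\|_{L^2}\lesssim\eps\delta^{1/4},\qquad \|g'\|_{L^6}\lesssim\eps,\qquad \|g'\|_{C^n}\lesssim\eps\delta^{-n-2}
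\]
for each fixed $n$. Interpolation between $L^2$ and $L^6$ gives $\|g-g'\|_{L^5}\lesssim\eps\delta^{1/40}$.

\smallskip\noindent\emph{Step 2: The normal control and its size.}
Choose $\varrho\in C_c^\infty(t_0,t_0+2\sigma)$ with $\varrho g'=g'$ and $\|\varrho\|_{C^n}\le C_n\delta^{-n}$. Define $h_0$ by \eqref{split}. Lemma~\ref{lem:dec} with $\lambda=\eps^{1/2}$ gives amplitudes such that
\[
S(a)=g'_{\rm tan},\qquad |a|_n\lesssim\eps^{1/2}\delta^{-n-2}.
\]
The control $h=h_0+h_k$ is supported in $I\times K_*$. By \eqref{hk},
\begin{equation}\label{sizeh}
\|h\|_{C^m}\lesssim\eps^{1/2}\delta^{-m-3}k^{2m+1}=\eps^{1/2}\delta^{-(111m+58)}=\eps^{3/8}.
\end{equation}

\smallskip\noindent\emph{Step 3: The final state.}
Apply Proposition~\ref{prop:nl} with $U=\ub$, whose trace is zero. By \eqref{split2},
\[
E\lesssim\eps\delta^{1/40}+\eps^2+\eps\delta^{-10}k^{-1/5}\lesssim\eps^{1+\gamma/40}.
\]
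For $C$ large, the solution therefore exists on $I$, and $r=u-\ub-v-w$ satisfies $\|r\|_{L^5(Q_I)}\lesssim\eps^{1+\gamma/40}$.

On $J=(t_0+3\sigma,t_0+4\sigma)$, the functions $h$, $v$ and $W$ vanish, so $u-\ub=w+r$. By \eqref{wW}, $\|u-\ub\|_{L^5(Q_J)}\le1$ for $C$ large. By \eqref{tail},
\[
\|w\|_{L^2(Q_J)}\lesssim\eps^{1/2}\delta^{-N-3}k^{1/2-2N}\le\eps^{1/2}\delta^{109N-31}\le\eps^2,
\]
if $N$ is large enough in terms of $m$. Estimate \eqref{smooth} on $J$ now gives
\begin{equation}\label{sizeu}
\|(u-\ub)(t_0+4\sigma)\|_V\lesssim\eps^{1+\gamma/40}.
\end{equation}
Let $s=\gamma/80$. For $C$ large, the condition $\eps\le e^{-C/\sigma^M}$ makes the implicit factors in \eqref{sizeh} and \eqref{sizeu} at most $\eps^{-s}$. This proves \eqref{step}.
\end{proof}

\subsection{Large data: proof of Theorem~\ref{thm:global}}
We now keep the amplitudes fixed and let $k$ tend to infinity.

\begin{prop}\label{prop:relax}
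Let $0<T_1<T_2\le T$. Let $U$ be a strong solution on $(0,T_2)$ with $U(0)\in V$. Assume that $U$ vanishes on $(0,T_1)\times(\partial\Omega\setminus\Gamma)$ and on $(T_1,T_2)\times\partial\Omega$. For every $\eta>0$, there is $h\in\cU(0,T_1)$ such that the solution of \eqref{NS} with $u(0)=U(0)$ exists on $(0,T_2)$ and $\|(u-U)(T_2)\|_V\le\eta$.
\end{prop}

\begin{proof}
Let $\eta'>0$ be small. Approximate the trace of $U$ in $L^5$ by some $g'\in C_c^\infty((0,T_1)\times\Gamma)^d$. By \eqref{split2} and Lemma~\ref{lem:dec}, we obtain $h_0$, a family of phases and amplitudes, with time supports in $(0,T_1)$, such that
\[
\|U-h_0\nu-S(a)\|_{L^5((0,T_2)\times\partial\Omega)}\le\eta' .
\]
Apply Proposition~\ref{prop:nl} on $(0,T_2)$ with $v=0$. Recall that $C_0$ does not depend on the phases. For $k$ large, $E\le2\eta'$, and $\|w-W\|_{L^5}\le\eta'$ by \eqref{wW}. On $J=(T_1,T_2)$ we have $W=0$, hence $\|u-U\|_{L^5(Q_J)}\le(4C_0+1)\eta'$. We conclude by \eqref{smooth}.
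\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
\emph{Case} (a). Fix $T_2\in(T_1,T)$ and extend $U$ by $\ub$ on $(T_1,T_2)$. Proposition~\ref{prop:relax} brings the state arbitrarily close to $\ub(T_2)$ in $V$. Theorem~\ref{thm:local} on $(T_2,T)$ then brings it to $\ub(T)$.

\smallskip\noindent\emph{Case} (b). By the same argument, it suffices to construct strong solutions $U$ on $(0,T/2)$ with $U(0)=u_0$, with zero trace for $t>T/4$, and with $\|(U-\ub)(T/2)\|_V$ arbitrarily small. We use a fast translation, which is the simplest form of the flushing flows of the return method \cite[Chapter~6]{C07}.

Let $\mathcal M$ be $\R^d$ under (H$_{\rm dom}$) and $\T^{d-1}\times\R$ under (H$_{\rm ch}$). Extend $u_0$, $\ub$ and $f$ by zero to $\mathcal M$. Choose a multiple $\xi$ of $e_d$ such that $\Omega+\xi$ does not meet $\Omega$. For small $\sigma>0$, choose a smooth path $\xi_\sigma:[0,\sigma]\to\R e_d$, equal to $0$ near $t=0$ and to $\xi$ near $t=\sigma$.

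Let $Z$ solve the Navier--Stokes equations on $\mathcal M$ with force $f(t,\cdot+\xi_\sigma(t))$ and with the divergence-free initial datum
\[
Z_0=u_0+\ub(0,\cdot+\xi)\in H^1(\mathcal M).
\]
The datum is fixed, and the norm of the force in $L^2((0,\sigma)\times\mathcal M)$ tends to zero with $\sigma$. By local well-posedness in $H^1$, $Z$ is strong on $(0,\sigma)$ for small $\sigma$, and $Z(\sigma)\to Z_0$ in $H^1(\mathcal M)$. On $(0,\sigma)\times\Omega$, set
\[
U(t,x)=Z(t,x-\xi_\sigma(t))+\xi_\sigma'(t).
\]
This is a strong solution, since the acceleration is absorbed by the pressure $-\xi_\sigma''(t)\cdot x$, which depends only on $t$ and $x_d$. Moreover $U(0)=u_0$, and $(U-\ub)(\sigma)$ is the restriction to $\Omega$ of
\[
z_\sigma=(Z(\sigma)-Z_0)(\cdot-\xi)+\ub(0)-\ub(\sigma).
\]
The field $z_\sigma$ is divergence-free and tends to zero in $H^1(\mathcal M)$.

Let $\varrho$ be smooth, equal to $1$ for $t\le T/8$ and to $0$ for $t\ge T/4$. Let $\ell(t)$ be the restriction to $\Omega$ of $\varrho(t)e^{(t-\sigma)\Delta}z_\sigma$, where $e^{t\Delta}$ is the heat semigroup on $\mathcal M$. Then $\|\ell\|_{X(\sigma,T/2)}\to0$. Proposition~\ref{prop:wp}(ii) extends $U$ to $(0,T/2)$, with zero trace for $t>T/4$ and with $\|U-\ub\|_{X(\sigma,T/2)}\to0$.
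\end{proof}

\appendix
\section{Observability of the Stokes system in the channel}\label{app}

We prove \eqref{obs} with $M=1$, for $\widetilde\Omega=\T^{d-1}\times(0,2L)$, $\omega=\T^{d-1}\times(L,2L)$ and $U=0$. We use the Lebeau--Robbiano method in the form given by Miller \cite{M10}. For a nonnegative self-adjoint operator, it yields observability of the final state in time $\sigma\le1$ with constant $e^{C/\sigma}$, provided that
\begin{equation}\label{spec}
\|\varphi\|_{L^2(\widetilde\Omega)}\le e^{C\sqrt\Lambda}\|\varphi\|_{L^2(\omega)}
\end{equation}
for all $\Lambda\ge1$ and all sums $\varphi$ of eigenfunctions with eigenvalues at most $\Lambda$.

The Stokes operator commutes with horizontal translations. By Parseval's identity, it suffices to prove \eqref{spec} for $\varphi=e^{in\cdot x'}\phi(x_d)$, uniformly in $n\in\Z^{d-1}$. For fixed $n$, the quadratic form is $\int_0^{2L}(|\phi'|^2+|n|^2|\phi|^2)$, restricted to a subspace of $H^1_0(0,2L)^d$. By the min-max principle, every eigenvalue $\lambda$ exceeds $|n|^2$, and at most $C\sqrt\Lambda$ of them are less than or equal to $\Lambda$.

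The pressure is harmonic, so each eigenfunction satisfies $\Delta(\Delta+\lambda)\varphi=0$. If $n\ne0$, its components are therefore combinations of $e^{\pm|n|x_d}$ and $e^{\pm i\sqrt{\lambda-|n|^2}\,x_d}$. If $n=0$, the last component vanishes and the others are sines. Hence each component of $\phi$ has the form
\[
\psi(x_d)=\sum_{j=1}^Nc_je^{z_jx_d},\qquad N\le C\sqrt\Lambda,\qquad |\re z_j|\le\sqrt\Lambda .
\]
The Tur\'an--Nazarov inequality \cite{N94} states that, for every set $\mathcal E\subset(0,2L)$ of positive measure,
\[
\sup_{(0,2L)}|\psi|\le e^{2L\max_j|\re z_j|}\Big(\frac{CL}{|\mathcal E|}\Big)^{N-1}\sup_{\mathcal E}|\psi| .
\]
Take for $\mathcal E$ the set of points of $(L,2L)$ where $|\psi|^2\le\frac2L\|\psi\|_{L^2(L,2L)}^2$. Its measure is at least $L/2$, and \eqref{spec} follows.

\end{document}
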